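# Sorting with log₂ n! + O(n^{1−ε}) comparisons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for an absolute constant ε > 0, a deterministic polynomial-time algorithm sorts n keys with at most log₂ n! + O(n^{1−ε}) comparisons in the worst case. The best previous bound was Sergeev's log₂ n! + o(n). The proof uses a deliberately skewed sample pivot, analysed through its value rather than its rank.

## 1. Introduction

Write lg = log₂. Sorting n distinct keys requires at least lg n! comparisons, and it is a classical problem to determine how closely this bound can be approached [5, §5.3.1].

**Previous results.**

- Ford and Johnson [1] use at most lg n! + 0.114n + O(log n) comparisons in the worst case.
- Iwama and Teruyama [4] use at most lg n! + 0.033n + O(log n) on average.
- Taranovsky [10] described an average-case bound of lg n! + o(n). Under an unproved randomization assumption, he obtained lg n! + O(n^{1−ε}) on average.
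- Sergeev [9] proved lg n! + o(n) in the worst case, with a remainder of about n/(log n)^{1/5}.

The statements of [10] and the rate in [9] are quoted from memory. No proof below depends on them.

**New results.** To my knowledge, no unconditional power saving was known, even on average. We prove one in the worst case.

**Theorem 1.** There are ε > 0 and a deterministic polynomial-time algorithm that sorts any n distinct keys with at most lg n! + O(n^{1−ε}) comparisons.

This follows from a statement about batched binary search.

**Theorem 2.** There are constants 0 < α ≤ 1 and c with the following property. Given ℓ−1 sorted keys, any b further keys can be assigned to their ℓ gaps, deterministically and in polynomial time, with at most
$$b\big(\lg \ell+O(\ell^{-\alpha})\big)+O(\ell^{c})$$
comparisons.

The proof is by compactness and gives no numerical value of ε. The true order of the remainder remains open.

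**The idea and its sources.** Nebel, Wild and Martínez [6] show that a skewed order statistic of a sample can be a better pivot than a central one. They analyse it by conditioning on pivot *values*, which are Dirichlet distributed and make the remaining keys independent. We apply this idea to the maximum of a knockout tournament. Given its value, the subtournaments it defeated are independent. A single fine adjustment of this pivot therefore adjusts the search intervals of many keys at once (Lemma 9).

Comparisons between keys awaiting insertion are used in [3, 4, 9, 10], and stocks of partly processed groups in [8, 9]. Our scheduler uses the quadratic-potential ("backpressure") method [2]. The resulting duality is in the spirit of [7].

## 2. From prices to algorithms

Fix integers k, ℓ ≥ 1. Identify the sorted keys with 1, …, ℓ−1 and the other keys with non-integer points of (0, ℓ).

A **state** is a set $X\subseteq[0,\ell]^d$, with 1 ≤ d ≤ k and volume |X| > 0, defined by inequalities of the forms $x_i\le t$, $x_i\ge t$ (t an integer) and $x_i\le x_j$. States that differ by a permutation of coordinates are identified. For fixed k there are $O(\ell^{2k})$ states. A **cut** divides a state into two states, its *sides*, by a hyperplane $x_i=t$ or $x_i=x_j$.

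The projections $[l_i,r_i]$ of a state have integer endpoints. Let $w_i=r_i-l_i$. A constraint $x_i\le x_j$ implies $l_i\le l_j$ and $r_i\le r_j$. Taking a linear extension π of the constraints gives the following fact.

**(G)** When its bounding box is rescaled to the unit cube, X contains the simplex $x_{\pi(1)}\le\dots\le x_{\pi(d)}$. In particular, X contains an integer point, and $|X|\ge\prod_i w_i/k!$.

Put $\zeta=\ell^{-2}$. A **price** is a function f ≥ 0 on states such that, whenever the sets involved are states:

- (P1) $f([i,i+1])\le\zeta$.
- (P2) $f(X)\le f(Y)+\zeta$ if $X\subseteq Y$.
- (P3) $|f(X\times Y)-f(X)-f(Y)|\le\zeta$.
- (P4) $f(X)\le 1+\max(f(X'),f(X''))+\zeta$ for every cut of X into X′ and X″.

Repeated halving, followed by (P2) and (P3), gives for intervals J and states X
$$f(J)\le\lceil\lg|J|\rceil+1/\ell,\qquad f(X)\le\sum_i\lg w_i+3k.\tag{1}$$

Sections 3–7 prove the following theorem.

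**Theorem 3.** There are k, M and 0 < α ≤ 1 such that, for every ℓ, every price satisfies $f([0,\ell])\le\lg\ell+M\ell^{-\alpha}$.

**Proof of Theorem 2.** Take k from Theorem 3. A *packet* is a tuple of keys together with a state known to contain it. A packet may include dummy keys, which are known integers. Comparing with a dummy costs at most one real comparison, and ties are broken arbitrarily.

We allow these operations.

- Discard a packet whose state is a unit interval.
- Replace a packet's state by a larger state.
- Split a packet X×Y into two packets, or join two packets.
- Extend a packet X to X×Y with dummies, using an integer point of Y.
- Perform a cut.

A cut costs 1, and the other operations cost 0. Let q(X) be the number of packets with state X, and put
$$\Phi=\sum_X \frac{q(X)^2}{6\ell^2},\qquad f(X)=\frac{q(X)}{3\ell^2}.$$
An available operation is *profitable* if, for every outcome, Φ decreases by more than its cost. The algorithm performs profitable operations while any exist. Otherwise it admits a new key as a packet [0, ℓ].

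When no operation is profitable, f is a price. Indeed, an operation changes Φ by the total f-value of its outputs, minus that of its inputs, plus a term in [0, 5ζ/6]. This gives (P1)–(P4) whenever the inputs are present. If all inputs are absent, the inequality is trivial. If one factor of a join is absent, its f-value is 0 and the dummy operation gives the inequality. If X = Y and q(X) = 1, then f(X) + f(Y) ≤ ζ.

By Theorem 3, each admission raises Φ by at most $\lg\ell+M\ell^{-\alpha}+\zeta$. These increases pay for all operations performed. At the end, (1) gives $q(X)=O(\ell^2\log 2\ell)$ for every X. Binary search finishes the remaining keys with $O(\ell^{2k+3})$ comparisons, so we may take c = 2k+3.

Each operation lowers Φ by at least 1/(6ℓ²), and there are polynomially many types of operation. The running time is therefore polynomial. ∎

**Proof of Theorem 1.** Suppose m keys are sorted, where m exceeds a suitable constant. Put $\lambda=\lfloor m^{1/(c+3)}\rfloor$ and $b=\lambda^{c+1}$. Choose j with $m/(2\lambda)<2^j\le m/\lambda$.

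Group the m+1 gaps into $\ell=\lceil (m+1)/(2^j-b)\rceil=\Theta(\lambda)$ consecutive blocks, each of at most $2^j-b$ gaps. Assign the next b keys to blocks by Theorem 2, and then insert them one at a time. No block ever has more than $2^j$ gaps, so each insertion costs at most j.

Since $b/2^j\le 2/\lambda$, we have $\lg\ell+j\le\lg(m+1)+O(1/\lambda)$. Also $\ell^c=O(b/\lambda)$. The amortized cost of the i-th key is thus at most $\lg i+O(i^{-\alpha/(c+3)})$. An incomplete last batch adds $O(n^{c/(c+3)})$. Summing proves the theorem with ε = α/(c+3). ∎

## 3. Zooming in on a counterexample

If Theorem 3 fails, some interval is almost maximally overpriced. We will show that this property spreads to an interval whose length is just below a power of two, contradicting (1).

We measure the shortfall from maximal overpricing by a **deficit** u. It is defined on states rescaled into unit cubes, with grid mesh at most γ in every coordinate, and it will satisfy:

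- (U1) $u(X)\ge-\gamma/|X|$.
- (U2) Every cut of X has a side X′ with $u(X')\le u(X)+\ln(2|X'|/|X|)+\gamma$.
- (U3) $|u(X\times Y)-u(X)-u(Y)|\le\gamma$, and $u([0,1])\le\gamma$.

The *fraction* of a part of X is its volume divided by |X|.

**Lemma 4 (forcing).** Assume (U1) and (U2). Let u(X) ≤ h, where 4γ/|X| ≤ h ≤ 1/12.

(a) A side of a cut with fraction 1/2+β, where 2h ≤ β ≤ 1/4, has deficit at most 3β.

(b) For any coordinate and either direction, some threshold cut has, in that direction, a side with fraction in [1/2, 1/2+3h] and deficit at most 9h.

*Proof.* (a) The other side has deficit at least −h by (U1). If it satisfied (U2), its deficit would be at most h + ln(1−2β) + γ < −h. So the given side satisfies (U2), and its deficit is at most h + 2β + γ ≤ 3β.

(b) One grid step changes the fraction by at most γ/|X| ≤ h/4. Choose β ∈ [2h, 3h] and apply (a). ∎

We call an application of (b) **pushing** the coordinate up or down.

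**Lemma 5.** For each k there is $C_k\ge1$ with the following property. Suppose $\alpha\le1/C_k$ and a price satisfies $f([0,\ell])>\lg\ell+\ell^{-\alpha}/\alpha$. Then there are an integer interval $I^*$ and 0 < η ≤ 4 such that
$$u(X)=(\lg|X|+d\eta-f(X))\ln2,\qquad X\subseteq (I^*)^d,$$
satisfies (U1)–(U3) and the mesh bound, with $\gamma=C_k\alpha\eta$, after $I^*$ is rescaled to [0,1]. The volume in this definition of u is taken before rescaling.

*Proof.* Constants in this proof depend only on k. Let
$$M=\max_X\frac{f(X)-\lg|X|}{\sum_i w_i(X)^{-\alpha}}>\frac1\alpha .$$
Let $X^*$ attain the maximum, and put $E=f(X^*)-\lg|X^*|$. By (1) and (G), E = O(1).

For $X\subseteq X^*$ put $u^*(X)=(\lg|X|+E-f(X))\ln 2$, so that $u^*(X^*)=0$. Rescale the bounding box of $X^*$ to the unit cube. If X has rescaled volume v, each of its rescaled widths is at least v. Maximality of M gives
$$f(X)-\lg|X|\le Ev^{-\alpha}\le E+\alpha E/v .$$
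Moreover, $\zeta\le1/w_i(X^*)\le\alpha E$. Thus $u^*$ satisfies (U1), (U2) and the mesh bound with error αE.

By (G), $X^*$ contains a cube of rescaled half-side 1/(2k+2). Push the coordinates in turn, always toward the median half that contains the centre of this cube. Each push removes at least a quarter of the current volume. By (G), it therefore removes at least a 1/(4k!) fraction of the width in that coordinate.

After O(1) pushes, all widths are at most 1/(2k+2). Lemma 4 applies throughout if $C_k$ is large enough. The bounding box of the resulting state lies in $X^*$, and only threshold cuts were made. Hence the state is itself a box $\prod I_i$. It has rescaled volume Ω(1) and deficit O(αE).

The numbers $M|I_i|^{-\alpha}-(f(I_i)-\lg|I_i|)$ are nonnegative. Their sum is O(αE), by (P3) and the bounds
$$E\le\sum_i M|I_i|^{-\alpha}\le E+O(\alpha E).$$
Let $I^*$ be the shortest $I_i$, and put $\eta=M|I^*|^{-\alpha}\ge E/k$. Then
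$$f(I^*)-\lg|I^*|\ge\eta-O(\alpha\eta).$$
This gives u([0,1]) ≤ γ and, by (1), η ≤ 4.

For $X\subseteq(I^*)^d$ of relative volume v, maximality gives $f(X)-\lg|X|\le d\eta+k\alpha\eta/v$, which is (U1). The remaining claims follow from (P3), (P4) and $\zeta\le1/|I^*|\le\alpha\eta$. ∎

**Suppose from now on that Theorem 3 is false.** For ν = 1, 2, …, apply Lemma 5 with k = ν and $\alpha=1/(\nu C_\nu)$. We obtain a sequence of deficits with
$$k\to\infty,\qquad \eta\le4,\qquad \gamma=o(\eta).$$
Asymptotic notation now refers to ν → ∞, and we usually suppress the index ν.

For a real interval [a,b] ⊆ [0,1], define
$$\bar u([a,b])=\min_{[a',b']}\ \max\big(u([a',b']),\,|a-a'|,\,|b-b'|\big),$$
where the minimum is over grid intervals. The function ū is nonnegative and 1-Lipschitz in the endpoints.

Put Z = [0.2, 0.3] and ρ = 10⁻⁹. Let 𝓕 be the compact family of intervals with centre in Z and radius in [ρ, 10ρ]. Let Δ be the maximum of ū on 𝓕.

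**Proposition 6.** If δ → 0 and γ = o(δ), then Δ = o(δ).

**Proof of Theorem 3, given Proposition 6.** Take $\delta=\sqrt{\gamma\eta}=o(\eta)$. Choose λ ∈ [4ρ, 8ρ) such that $\lambda|I^*|$ is a power of two. Apply the proposition to a member of 𝓕 of length λ−2δ. It gives a grid interval J with length in [λ−4δ, λ] and u(J) ≤ δ.

On the other hand, (1) gives $f(J)\le\lg(\lambda|I^*|)+\gamma$. Hence u(J) ≥ η ln 2 − O(δ), a contradiction. ∎

It remains to prove Proposition 6.

## 4. Tournament pivots

Put $\sigma=\sqrt{\gamma\delta}$, so that γ = o(σ) and σ = o(δ). Call a sequence of intervals **tight** if ū = o(δ) along it.

In each construction below, dimensions stay bounded and volumes stay bounded away from zero as ν → ∞. Grid rounding and the errors in (U1) and (U3) are therefore o(σ). So if σ ≤ h → 0, Lemma 4 applies to any of these states with deficit at most h. If such a state is a product, each factor has deficit at most 2h.

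We may work inside a grid interval whose length has a positive limit, rescaling it to [0,1] in either orientation. We call these its *own coordinates*. The values of u and ū are kept unchanged.

Let $T_0(t)=[0,t]$, whose single coordinate is its *root*. Let $T_{j+1}(t)$ be the half of $T_j(t)\times T_j(t)$ in which the first root is the larger. That root is the new root. The two halves differ only by a permutation of coordinates, so
$$u(T_{j+1}(t))\le2u(T_j(t))+2\gamma.\tag{2}$$

The root of $T_j$ has one subtree of each rank 0, …, j−1. More generally, let $H_D(a,b)$ consist of a root y ∈ [a,b] with one subtree of each rank j ∈ D below it.

The decoupling we need is this: **given y, the subtrees are independent uniform points of $T_j(y)$.** Since $|T_j(y)|$ is proportional to $y^{2^j}$, the root has density proportional to $y^{\sum_{j\in D}2^j}$. In $T_j(1)$ this is the Beta($2^j$,1) law of a sample maximum.

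For such a root and ω ≥ 1, the quantity $G=(\mathbb E\,y^\omega)^{1/\omega}$ satisfies
$$0<\partial G/\partial a\le(b/a)^{\omega-1}.\tag{3}$$
Indeed, the density φ is nondecreasing, so φ(a) ≤ 1/(b−a). Hence $\partial_a\mathbb E\,y^\omega=\varphi(a)(\mathbb E\,y^\omega-a^\omega)$ lies in $(0,\omega b^{\omega-1}]$.

**Lemma 7.** For each j ≥ 2 there is $c_j\in[2^{-1-2^{-j}},1/2]$ with the following property. Suppose t is bounded away from 0 and $u(T_j(t))\le h$, where σ ≤ h → 0. Then some grid point $x_0=c_jt+O(h)$ satisfies $u([0,x_0])=O(h)$. The implied constants do not depend on j.

*Proof.* Push the root up. Its range becomes [a,t], with $a=2^{-2^{-j}}t+O(h)$. Let D = {1, …, j−1}, and let ȳ be the mean of the root of $H_D(a,t)$.

Let x be the child of rank 0. For $x_0\le a$, the part $x\le x_0$ is the product $[0,x_0]\times H_D(a,t)$, with fraction $x_0/\bar y$. Since a/ȳ > 3/4, pushing x down gives such a product, with $x_0=\bar y/2+O(h)$ and deficit O(h).

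Define $2c_j$ as the mean of the root of $H_D(2^{-2^{-j}},1)$, and apply (3) with ω = 1. ∎

**Lemma 8.** Suppose a grid interval, written as [0,1] in its own coordinates, has deficit o(δ). Fix integers N ≥ 2 and i ≥ 0, and put $s=c_N2^{-i2^{-N}}$. Then some grid point s′ = s + o(δ) satisfies u([0,s′]) = o(δ).

*Proof.* By (2), $T_N(1)$ has deficit o(δ). Pushing its root down i times gives $T_N(t)$, with $t=2^{-i2^{-N}}+o(\delta)$ and deficit o(δ). Apply Lemma 7. ∎

These numbers s are dense in (0, 1/2). Apply Lemma 8 to the original unit interval, and then to [0,s′] with the orientation reversed. This shows:

**(D)** Fixed tight intervals are dense among the intervals [a,b] with b/2 < a < b < 1/2.

By (D) and the Lipschitz property, Δ → 0. It suffices to prove Proposition 6 with max(δ, Δ) in place of δ, because Δ = o(max(δ, Δ)) implies Δ = o(δ). **We therefore assume Δ ≤ δ.**

## 5. One tuned pivot serves many keys

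We use one member of 𝓕, at deficit O(δ), to tune a pivot. That deficit is then divided among arbitrarily many output intervals.

**Lemma 9.** Let $[a_\nu,b_\nu]\to[a,b]$ be tight. Suppose a < p < q < a + (b−a)/10 and [p,b] ⊆ Z. Then
$$\int_p^q\bar u([a_\nu,x])\,dx=o(\delta).$$

*Proof.* By the Lipschitz property, we may assume that $[a_\nu,b_\nu]$ is a grid interval of deficit o(δ). Use its own coordinates. By a finite covering, it suffices to show
$$\int_\tau^{1.1\tau}\bar u([0,t])\,dt=o(\delta)\tag{4}$$
for each fixed τ with 0.9(p−a)/(b−a) ≤ τ ≤ 0.1.

Put $r_0=\rho/(\tau(b-a))$. For large ν, every interval with centre in [1.5τ, 1/2] and radius in $[2\tau r_0,\,6.6\tau r_0]$ belongs to 𝓕.

Fix a large even integer K. **Constants in O(·) below may depend on τ and b−a, but not on K.** The rate of the o(·) terms may depend on K.

*Ideal parameters.* Let $A=2^{-2^{-K}}$, so that $1-A\le2^{-K}$. Put
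$$D_1=\{0,\dots,K-1\},\qquad D_j=D_1\setminus\{2,\dots,j\}\quad(2\le j\le K/2).$$
Let ȳ be the mean of the root of $H_{D_1}(A,1)$. For $r\in[r_0,2r_0]$, let m(r) be the median of the density proportional to
$$y^{2^K-1}(y-\bar y+r)\quad\text{on }[A,1].\tag{5}$$
For large K this density is positive and varies by a factor of at most 3.

For r < r′, the ratio $(y-\bar y+r)/(y-\bar y+r')$ is strictly increasing in y. Hence m(r) is strictly decreasing. It is also continuous, so its range is a nondegenerate compact interval Λ ⊂ (A,1).

For m ∈ Λ and 2 ≤ j ≤ K/2, define
$$t_j(m)=c_j\big(\tfrac12\,\mathbb E\,y^{2^j}\big)^{2^{-j}},$$
where y is the root of $H_{D_j}(m,1)$. Then $t_j(m)\in[1/3,1/2]$. By (3), $t_j$ has a positive continuous derivative.

We claim that, for each fixed s ∈ [2τ, 3.3τ] of the form given in Lemma 8,
$$\sum_{j=2}^{K/2}\bar u([0,s\,t_j(m)])=O(\delta)\quad\text{uniformly in }m\in\Lambda,\tag{6}$$
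with a constant independent of s and K.

*Step 1: tune the pivot.* Write m = m(r). Lemma 8, inequality (2) and one upward push give a state $H=H_{D_1}(a',s')$ of deficit o(δ), with a′ = sA + o(δ) and s′ = s + o(δ).

Let $C_0$ be a large constant. The interval with centre $s\bar y-C_0\delta$ and radius sr belongs to 𝓕. Choose a grid interval J witnessing that its ū-value is at most δ. For large K, J contains [a′,s′].

Let x be the coordinate of J and y the root of H. The product H×J has deficit at most 2δ. Its part x ≤ y has fraction
$$\frac12+\frac{\mathbb E\,y-\operatorname{centre}(J)}{|J|}.$$
For a suitable $C_0$ independent of K, the second term is at least 4δ and is O(δ). By Lemma 4(a), this part has deficit O(δ).

In this part, the distribution function of y/s is within O(δ) of that of (5). Push y up. The normalized density (5) is at least $2^K/3$, so the threshold is
$$m'=sm+O(2^{-K}\delta).$$

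Now push x down. For large K, the part x ≤ m′ has fraction at least 3/4, so the threshold is below m′. The result is a product with factor $H_{D_1}(m',s')$. This factor therefore has deficit O(δ).

*Step 2: detach the subtrees.* Put $U_j=u(H_{D_j}(m',s'))$, and choose h = O(δ) with $h\ge\max(\delta,U_1)$. Let L = K/2−1 and $\theta=2^{1-L}$. We show by induction that
$$U_j\le(1-\theta)^{1-j}h+o(\delta).\tag{7}$$
For large K, the right side is less than 2h for all j ≤ K/2.

Let 2 ≤ j ≤ K/2. Write $X=H_{D_{j-1}}(m',s')$, $U=U_{j-1}$ and $V=\min(U_j,3h)$. Both U and V are O(δ) and at least −o(δ).

Let z be the root of the subtree of rank j. For t ≤ m′, the part z ≤ t of X is
$$T_j(t)\times H_{D_j}(m',s').$$
Its fraction is $t^{2^j}/\mu$, where $\mu=\mathbb E\,y^{2^j}$ in $H_{D_j}(m',s')$. At t = m′ this fraction is at least $A^{2^j}\ge1-2^{-K/2}$.

Slice X along z into slabs $R_1,\dots,R_{L+1}$, from bottom to top. Up to rounding errors o(σ), give
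$$R_{L+1}\text{ the fraction }2^{-L}e^{-U-\sigma},\qquad R_i\text{ the fraction }2^{-i}e^{V-U-\sigma}\quad(2\le i\le L).$$
The top slab has fraction greater than $2^{-K/2}$, so all other slabs lie below m′. They have $H_{D_j}(m',s')$ as a factor, and hence deficit at least V − o(σ). The top slab has deficit at least −o(σ).

Put $W(R)=(|R|/|X|)\,e^{-u(R)}$. Property (U2) says that
$$W(R)\le2e^\gamma\max(W(R'),W(R''))$$
for every cut of R into R′ and R″. The slabs satisfy
$$W(R_i)\le2^{-\min(i,L)}e^{-U-\sigma+o(\sigma)}\qquad(2\le i\le L+1).$$
Merging them from the top gives
$$W(R_2\cup\dots\cup R_{L+1})\le\tfrac12e^{-U-\sigma+o(\sigma)}.$$
Since $W(X)=e^{-U}$ and γ = o(σ), the side $R_1$ must be the one satisfying (U2).

Let w be the fraction of $R_1$, and put $\xi_j=U-(1-\theta)V$. Summing the other fractions, and using δ² + σ = o(δ), gives
$$2w=1+\xi_j+o(\delta).$$
Thus $u(R_1)\le U+\xi_j+o(\delta)$. Since $R_1=T_j(t)\times H_{D_j}(m',s')$ with $t=(w\mu)^{2^{-j}}$, we obtain
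$$-o(\delta)\le u(T_j(t))\le U-V+\xi_j+o(\delta)\le2\xi_j+o(\delta).\tag{8}$$

In particular $\xi_j\ge-o(\delta)$, so V ≤ U/(1−θ) + o(δ) < 3h. Therefore $V=U_j$, and (7) follows.

The $\xi_j$ now telescope:
$$\sum_{j=2}^{K/2}|\xi_j|=U_1-U_{K/2}+\theta\sum_{j=2}^{K/2}U_j+o(\delta)\le h+\theta Kh+o(\delta)=O(\delta).$$
By (3) and the estimates for m′, s′ and w,
$$c_jt=s\,t_j(m)+O(|\xi_j|+2^{-K}\delta).$$
Lemma 7 and (8) then give $\bar u([0,s\,t_j(m)])=O(|\xi_j|+2^{-K}\delta)$. Summing over j proves (6).

*Step 3: average.* Let m be uniform on Λ. Then $\ln t_j(m)$ has a Riemann-integrable density $g_j$, supported in [ln(1/3), ln(1/2)].

Put $\kappa=2^{-N}\ln2$ and $s_i=c_Ne^{-i\kappa}$. Choose N large, depending on K. Then $c_N>0.33$, and uniform convergence of Riemann sums gives
$$\kappa\sum_{i\ge0}g_j(x-\ln s_i)\ge\tfrac12$$
for all j and all x ∈ [ln τ, ln(1.1τ)]. Only indices with $s_i\in[2\tau,3.3\tau]$ contribute, and there are at most 1/κ of them.

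Average (6) over m, sum over these indices, and multiply by κ. Since ū ≥ 0, we get
$$\frac{K/2-1}{2}\int_\tau^{1.1\tau}\bar u([0,t])\,\frac{dt}{t}=O(\delta).$$
The constant does not depend on K. Letting first ν → ∞ and then K → ∞ proves (4). ∎

## 6. From most intervals to a prescribed interval

**Lemma 10.** Let $Q_\nu\in\mathcal F$ have centres converging to z. Let 𝓡 be the rectangle of intervals [v,x] with
$$z-10^{-5}\le v\le z-\rho/2,\qquad z+\rho/2\le x\le z+10^{-5}.$$
Suppose σ ≤ h → 0, and ū ≤ h on 𝓡 outside a set of area o(1). Then $\bar u(Q_\nu)=O(h)$.

*Proof.* We construct the target from two intervals, and each of those from two more. This leaves enough freedom to avoid the exceptional set.

*One step.* Let Q = [a,b] have length λ ∈ [2ρ, 160ρ]. For p ∈ [a−4λ, a−3λ], define
$$g=\sqrt{2(a-p)^2-(b-p)^2},\qquad I=[p,b+g],\qquad J=[p+g,b].$$
These *parents* are concentric. They satisfy Q ⊂ J ⊂ I and |I| < 8λ. We claim that there is a constant $C_1\ge1$ such that
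$$\bar u(I)\le h\ \text{ and }\ \bar u(J+8h)\le h\quad\Longrightarrow\quad\bar u(Q)\le C_1h,\tag{9}$$
where J+8h denotes a translate.

Take grid intervals witnessing the two hypotheses, with coordinates x and y respectively. Their product has deficit at most 3h. The centre of the second exceeds that of the first by between 6h and 10h. By Lemma 4(a), the part x ≤ y has deficit O(h).

In this part, the distribution function of y is within O(h) of that of the density proportional to y−p on J. The median of that density is a, because
$$2(a-p)^2=g^2+(b-p)^2.$$
Pushing y up therefore gives it the range [a+O(h), b+O(h)].

The fraction in which x lies below this whole range is now at least 6/7 − O(h). Pushing x down yields a product of two intervals, which proves (9).

*Two steps.* Apply this construction to $Q_\nu$, and its mirror image to each parent. For a parent [a′,b′], the mirror construction has a parameter p′. Put B = p′−a′, m = p′−b′ and $g'=\sqrt{2m^2-B^2}$. The two *grandparents* are
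$$I'=[a'-g',\,p'],\qquad J'=[a',\,p'-g'].$$

We check that both are local diffeomorphisms as functions of (p,p′). We have B > g′. We also have 2m−B > g′, because 2m > B and
$$(2m-B)^2-g'^2=2(B-m)^2>0.$$
The same identity in the first step gives dg/dp < −1. So for either parent, writing dots for derivatives in p,
$$\dot a'\ne0,\qquad \dot a'\dot b'\le0.$$
The Jacobian determinants of J′ and I′ are respectively
$$\dot a'\Big(1-\frac{2m-B}{g'}\Big)\qquad\text{and}\qquad \dot a'\Big(1-\frac B{g'}\Big)+\frac{2m}{g'}\,\dot b'.$$
Both are nonzero, with sign opposite to that of $\dot a'$.

There are three parameters in all: p, and one value of p′ for each parent. Restrict them to a small box on which the four two-variable maps above are injective, with Jacobians bounded away from zero. The construction commutes with translation and scaling, so the size of the box and these bounds can be taken uniform in ν.

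Each grandparent contains $Q_\nu$ and has length at most $64|Q_\nu|<2\cdot10^{-6}$. It therefore lies in 𝓡, at a distance bounded away from zero from the boundary.

By (9) and its mirror image, $\bar u(Q_\nu)\le C_1^2h$ provided that four translates of the grandparents all have ū ≤ h. The translations are 0 and −8h for the parents of I, and $8C_1h$ and $8C_1h-8h$ for the parents of J. They do not depend on the parameters.

By the Jacobian bounds, each of the four conditions fails on an o(1) fraction of the parameter box. For large ν, some choice satisfies all four. ∎

## 7. Proof of Proposition 6

Suppose that Δ/δ is bounded away from zero along a subsequence. Choose $Q_\nu\in\mathcal F$ attaining Δ, and pass to a further subsequence on which the centres converge to some z ∈ Z. Assume z ≤ 0.25. Otherwise, use the mirror image of the argument below.

By (D), there is a fixed tight interval [a,b] with a within 10⁻⁵ of z−0.001 and b within 10⁻⁵ of z+0.04. Apply Lemma 9 to it with [p,q] = [z+0.0009, z+0.0011].

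By Markov's inequality, there is $h_1=o(\delta)$ with $h_1\ge\sigma$ such that
$$\bar u([a,2v-a])\le h_1$$
for all v in a set $G_\nu\subseteq[z-10^{-5},z-\rho/2]$ whose complement in this interval has length o(1). One upward push gives $\bar u([v,2v-a])=O(h_1)$, uniformly for $v\in G_\nu$.

Take any convergent sequence $v_\nu\in G_\nu$. The intervals $[v_\nu,2v_\nu-a]$ are tight and have length at least 0.00098. They satisfy the hypotheses of Lemma 9 with [p,q] = [z+ρ/2, z+10⁻⁵]. The same holds along every subsequence, so compactness gives
$$\sup_{v\in G_\nu}\int_{z+\rho/2}^{z+10^{-5}}\bar u([v,x])\,dx=o(\delta).$$

By Markov's inequality and Fubini's theorem, there is h = o(δ) with h ≥ σ such that ū ≤ h on 𝓡 outside a set of area o(1). Lemma 10 now gives
$$\Delta=\bar u(Q_\nu)=O(h)=o(\delta),$$
a contradiction. This proves Proposition 6, and with it Theorems 3, 2 and 1. ∎

## References

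1. L. R. Ford and S. M. Johnson. A tournament problem. *Amer. Math. Monthly* 66 (1959), 387–389.
2. L. Georgiadis, M. J. Neely and L. Tassiulas. Resource allocation and cross-layer control in wireless networks. *Foundations and Trends in Networking* 1 (2006), 1–144.
3. F. K. Hwang and S. Lin. Optimal merging of 2 elements with n elements. *Acta Informatica* 1 (1971), 145–158.
4. K. Iwama and J. Teruyama. Improved average complexity for comparison-based sorting. arXiv:1705.00849.
5. D. E. Knuth. *The Art of Computer Programming*, Vol. 3, 2nd ed. Addison-Wesley, 1998.
6. M. E. Nebel, S. Wild and C. Martínez. Analysis of pivot sampling in dual-pivot Quicksort. *Algorithmica* 75 (2016), 632–683.
7. R. Robere and J. Zuiddam. Amortized circuit complexity, formal complexity measures, and catalytic algorithms. FOCS 2021.
8. A. Schönhage, M. Paterson and N. Pippenger. Finding the median. *J. Comput. System Sci.* 13 (1976), 184–199.
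9. I. S. Sergeev. On the upper bound of the complexity of sorting. *Comput. Math. Math. Phys.* 61 (2021), 329–346. See also ECCC TR20-096.
10. D. Taranovsky. Sorting with an average of lg(n!)+o(n) comparisons. Online note and Theoretical Computer Science Stack Exchange post, c. 2018.
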